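\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Gap}{Gap}

\title{Polynomial Tests for Tensor PCA and Worst-Case Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study the cost of detecting the signal in the spiked tensor model of order $k\geq3$, at a signal-to-noise ratio $\beta=\la n^{(k-2)/4}$ below the unfolding threshold. We prove that every polynomial of moderate degree which detects the signal can be used, as a black box, to solve worst-case constraint satisfaction problems with almost $\tau=\la^{-4/(k-2)}$ variables. As a main application, under the non-uniform exponential time hypothesis, a test of polylogarithmic degree and polynomial cost exists if and only if $\la$ is bounded away from zero. This holds although tests of logarithmic degree succeed down to $\la\asymp(\log n)^{-(k-2)/4}$. For small constant $\la$, and for $\la$ a small negative power of $n$, the best cost is $n^{\tau^{1+o(1)}}$. In the latter case, evaluating any successful test in our degree range is NP-hard under non-uniform reductions.
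\end{abstract}

\section{Introduction}

Recovering a low rank signal from a noisy array is a basic task in the analysis of multiway data. Its standard model is the \emph{spiked tensor model} of Richard and Montanari \cite{RM}, in which we observe
\begin{align}\label{e:model}
X=\beta\, v_1\otimes v_2\otimes\cdots\otimes v_k+W\in(\mathbb R^n)^{\otimes k}.
\end{align}
Here $v_1,\dots,v_k$ are unknown unit vectors, and $W$ has independent $N(0,1/n)$ entries.

When $k=2$, the top singular value detects the signal above a constant value of $\beta$, through the transition found by Baik, Ben Arous and P\'ech\'e \cite{BBP}. When $k\geq3$, exhaustive search still succeeds at constant $\beta$, but all known efficient methods need much more. Write
\begin{align*}
\beta=\la n^{(k-2)/4},\qquad \tau=\la^{-4/(k-2)}.
\end{align*}
Ben Arous, Huang and Huang \cite{BHH} proved that every unfolding of $X$ into a matrix has its transition exactly at $\la=1$. They pointed out that it is open whether the scale $n^{(k-2)/4}$ is necessary for efficient algorithms.

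It is possible to go below $\la=1$ by spending more time. Trade-offs with logarithmic losses were obtained by Bhattiprolu, Guruswami and Lee \cite{BGL}, and by Wein, El Alaoui and Moore \cite{WEM}. For the symmetric model, Kothari and Xu \cite{KX} achieved time $n^{O(\tau)}$, and Li \cite{Li} independently reached every constant $\la>0$ in polynomial time. Li's test is a polynomial of slowly growing degree.

The evidence that one cannot do better is of two kinds. The first concerns particular methods. Sum-of-squares lower bounds are due to Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer \cite{HKP}, and to Potechin and Rajendran \cite{PR}. Kunisky, Wein and Bandeira \cite{KWB} showed that the least degree of a polynomial which detects the signal is of order $\tau$. The second kind assumes that another average-case problem is hard, as in the reductions of Brennan and Bresler \cite{BB} and of Bresler and Harbuzova \cite{BH}.

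The degree bound of \cite{KWB} is not a bound on time, and it leaves a real question open. Polynomials of degree $O(\log n)$, the usual proxy for efficient algorithms, detect the signal at $\la\asymp(\log n)^{-(k-2)/4}$. If just one of them could be evaluated quickly, the conjectured threshold would be wrong. The same question arises at $\la=n^{-\eps}$, since a polynomial of degree $n^{a}$ may well have a small circuit, as the determinant does.

In this paper, we answer this question from worst-case assumptions. We give a polynomial-size reduction from constraint satisfaction problems with $\tau^{1-o(1)}$ variables to the evaluation of \emph{any} polynomial which detects the signal and whose degree $D$ satisfies
\begin{align}\label{e:degree}
\log D\leq c\,(\log n)^{1/4}(\log\tau)^{3/4}.
\end{align}
This range contains all polylogarithmic degrees. For $\tau=n^a$ it reaches $n^{ca^{3/4}}$, which is far above the necessary degree $n^a$ when $a$ is small. Under the exponential time hypothesis for circuits, it follows that the polynomial-time threshold of these tests is $\beta\asymp n^{(k-2)/4}$, with no logarithmic correction, and that the exponent $\tau$ in the running time $n^{O(\tau)}$ is essentially optimal. To our knowledge, this is the first lower bound for tensor PCA which rests on a worst-case hypothesis. It does not cover arbitrary algorithms, and the problem in that generality remains open.

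The starting point is the expansion of invariant polynomials of a tensor over regular graphs, developed in this setting by Kunisky, Moore and Wein \cite{KMW}. Marx \cite{Marx} showed that constraint satisfaction is hard on every class of graphs of large treewidth. Curticapean, Dell and Marx \cite{CDM} showed that an exact linear combination of homomorphism counts is as hard as its hardest term. This is the closest precedent for our theorem, but it does not apply here. A test need not be invariant, and the terms responsible for its success can be exponentially smaller than the rest of it. We therefore evaluate the test near a random background tensor. The background is designed so that the second moment is a positive sum over graphs, dominated by graphs which contain expanders. We route the constraints through such an expander, and read off satisfiability from the size of one Taylor coefficient.

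The paper is organized as follows. In Section \ref{s:main}, we define polynomial tests and state the reduction. In Section \ref{s:TPCA}, we use it to locate the computational threshold. The proofs of the main results are in Section \ref{s:proof}.

\medskip\noindent\textbf{Notations }
We write $[d]=\{1,\dots,d\}$, and $\|\cdot\|$ is the Euclidean norm of a tensor. Graphs may have multiple edges but no loops, and $|H|$ is the number of vertices of $H$. A graph has \emph{expansion} $h$ if at least $h|S|$ edges leave every set $S$ containing at most half of the vertices. A $(\Delta,h)$-\emph{graph} has maximum degree at most $\Delta$ and expansion $h$. The order $k\geq3$ is fixed.

\section{Main Results}\label{s:main}

In this section, we state our results on polynomial tests. Section \ref{s:tests} gives the definitions and a known upper bound. Section \ref{s:reduction} gives the reduction, which is unconditional.

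\subsection{Polynomial Tests}\label{s:tests}

Let $v_1,\dots,v_k$ in \eqref{e:model} be independent and uniform on the unit sphere. We work with $Y=\sqrt nX$, and write $\bE_\beta$ for the expectation at signal-to-noise ratio $\beta$. A real polynomial $f(Y)$ is a \emph{test at} $\beta$ if
\begin{align}\label{e:test}
\bE_0f=0,\qquad \bE_0f^2=1,\qquad \bE_\beta f\geq1.
\end{align}
This asks very little: the signal has to move the mean by one null standard deviation. We assume nothing about the variance under the alternative, and no symmetry of $f$.

The \emph{cost} of $f$ is the size of the smallest Boolean circuit which returns $f(Y)$ with error at most $2^{-n}$, whenever the entries of $Y$ are multiples of $2^{-n}$ bounded by $2^n$. The circuit may work in any way. In particular, an algorithm for this task with running time $t$ gives $\cost(f)\leq t^{O(1)}$.

The following benchmark is the calculation of \cite{KWB}, adapted to the model \eqref{e:model}.

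\begin{proposition}\label{p:upper}
If $1\leq\tau\leq n/200$ and $\la\geq\tau^{-(k-2)/4}$, there is a test at $\beta=\la n^{(k-2)/4}$ of degree $O(\tau)$ and cost $n^{O(\tau)}$.
\end{proposition}

\subsection{Reduction from Constraint Satisfaction}\label{s:reduction}

Let $Q$ be a graph with $T$ vertices, which we call \emph{variables}. An \emph{instance} on $Q$ with alphabet $[N]$ gives, for each edge $ab$, a set of allowed pairs of values for $a$ and $b$. The problem $\Gap(Q,N,\gamma)$ is to distinguish satisfiable instances from those in which every assignment violates at least $\gamma T$ constraints.

\begin{theorem}\label{t:main}
Fix $\eta,\gamma,h>0$ and $\Delta$. There are constants $c,C,\tau_0>0$ such that the following holds for $n$ large enough. Let $\tau_0\leq\tau\leq n$ and $0\leq\la\leq\tau^{-(k-2)/4}$. Let $f$ be a test at $\beta=\la n^{(k-2)/4}$ whose degree $D$ satisfies \eqref{e:degree}. Then for every $(\Delta,h)$-graph $Q$ with $T\leq\tau^{1-\eta}$ vertices and every $N\leq n^c$, the problem $\Gap(Q,N,\gamma)$ is solved, on all instances, by a circuit of size at most
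\begin{align*}
n^C\cost(f).
\end{align*}
\end{theorem}

\begin{remark}
The exponent $C$ does not depend on $\tau$, $T$ or $D$. The reduction uses $f$ only through non-adaptive evaluations. It is non-uniform, because its advice depends on $f$ and $Q$.
\end{remark}

\section{Tensor PCA}\label{s:TPCA}

In this section, we combine Theorem \ref{t:main} with PCP theorems. We use the exponential time hypothesis \cite{IPZ} in its form for circuits.

\begin{assumption}\label{a:ETH}
There is $\delta_0>0$ such that, for all large $M$, circuits deciding the satisfiability of $3$-CNF formulas with $M$ clauses have size at least $2^{\delta_0M}$.
\end{assumption}

\begin{theorem}\label{t:tensor}
Fix $\eta>0$. There are $c,C,\tau_0>0$ with the following property. Let $\la\leq\tau^{-(k-2)/4}$, and let $f=f_n$ be tests at $\beta=\la n^{(k-2)/4}$ whose degrees satisfy \eqref{e:degree}.
\begin{enumerate}
\item[(a)] Suppose that $\tau\geq\tau_0$ is fixed, or that $(\log n)^C\leq\tau\leq n$. Under Assumption \ref{a:ETH},
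\begin{align*}
\cost(f)\geq n^{\tau^{1-\eta}},
\end{align*}
provided $n$ is large enough.
\item[(b)] Suppose that $\tau=n^a$ for a fixed $0<a\leq1$, so that \eqref{e:degree} reads $D\leq n^{ca^{3/4}}$. If $\cost(f_n)\leq n^{O(1)}$, then $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\end{enumerate}
\end{theorem}

The tests of Proposition \ref{p:upper} satisfy \eqref{e:degree} when $\tau$ is at most a small power of $n$. In that range, part (a) is therefore sharp up to the factor $\tau^{-\eta}$ in the exponent. It also identifies the polynomial-time threshold.

\begin{corollary}\label{c:threshold}
Suppose Assumption \ref{a:ETH} holds, and let $\la_n>0$. Tests at $\beta=\la_nn^{(k-2)/4}$ of degree at most $\exp((\log n)^{1/4})$ and cost $n^{O(1)}$ exist for all large $n$ if and only if $\liminf\la_n>0$.
\end{corollary}

\begin{proof}
If $\liminf\la_n>0$, apply Proposition \ref{p:upper} with a fixed $\tau$. Otherwise, apply Theorem \ref{t:tensor}(a), with $\eta=1/2$ and an arbitrarily large fixed $\tau$, along a subsequence on which $\la_n\to0$.
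\end{proof}

\begin{remark}
At $\la=(\log n)^{-(k-2)/4}$, tests of degree $O(\log n)$ exist, and under Assumption \ref{a:ETH} none of them has polynomial cost. Thus the low-degree heuristic is too optimistic for these tests. Counterexamples to the low-degree conjecture, such as that of Mao \cite{Mao}, go in the opposite direction.
\end{remark}

We need two forms of the PCP theorem. A map from formulas to instances \emph{has gap} $\gamma$ if it sends satisfiable formulas to satisfiable instances, and the other formulas to instances of the second kind in the definition of $\Gap(Q,N,\gamma)$.

\begin{lemma}\label{l:PCP}
There are constants $\Delta,h,\gamma$ for which the following maps with gap $\gamma$ exist on $3$-CNF formulas with $M$ clauses.
\begin{enumerate}
\item[(i)] For fixed $\eta>0$, large fixed $T$ and large $M$: a map to instances with alphabet size $N=\lfloor2^{M/T^{1-\eta}}\rfloor$ on $(\Delta,h)$-graphs with at most $T$ vertices, computable in time $O_T(N^{O(1)})$.
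\item[(ii)] A map to instances with constant alphabet on a $(\Delta,h)$-graph $Q_M$ which depends only on $M$ and has $M(\log M)^{O(1)}$ vertices, computable by circuits of size $M^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dinur's preprocessing lemma \cite{Dinur} turns any constraint graph into a bounded-degree expander of comparable size. It keeps the alphabet and satisfiability, and loses a constant factor in the gap. The new graph depends only on the old graph, and its loops carry trivial constraints and can be dropped. So we may ignore degree and expansion.

Part (i) is then the reduction of Guruswami, Lin, Ren, Sun and Wu \cite{GLRSW}. For a parameter $s$, it produces $s^{1+o(1)}$ constraints over an alphabet of size $2^{M/s^{1-o(1)}}$ with an absolute constant gap.

For (ii) we use the assignment tester of \cite[Section 9]{Dinur}; see also \cite{GM}. It maps a circuit of size $s$ to an instance with constant alphabet and $s(\log s)^{O(1)}$ constraints, whose variables include the inputs of the circuit. Every accepted input extends to a solution. Every extension of an input at relative distance $\theta$ from the accepted inputs violates a fraction $\Omega(\theta)$ of the constraints.

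Encode formulas by a systematic code with constant relative distance and linear-size encoding circuits \cite{Spielman}. Using sorting networks, a circuit of size $M(\log M)^{O(1)}$ checks that $y$ encodes a formula and that $w$ satisfies it, where $|w|\leq|y|$. Apply the tester to this one circuit. Given a formula, substitute its encoding for $y$ in the constraints, which does not change the graph. If the formula is unsatisfiable, then $(y,w)$ is at constant relative distance from the accepted inputs for every $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tensor}]
We apply Theorem \ref{t:main} with the constants of Lemma \ref{l:PCP}. It suffices to prove (a) with $4\eta$ in place of $\eta$.

For fixed $\tau$, take $T=\lfloor\tau^{1-\eta}\rfloor$ and $M=\lfloor cT^{1-\eta}\log_2n\rfloor$ in Lemma \ref{l:PCP}(i), so that $N\leq n^c$. The number of possible graphs is bounded in terms of $T$, and we include the circuit of Theorem \ref{t:main} for each of them. This decides formulas with $M$ clauses in size $O_T(n^C\cost(f))$. Assumption \ref{a:ETH} gives $\cost(f)\geq n^{\delta_0cT^{1-\eta}-C-1}$, which exceeds $n^{\tau^{1-4\eta}}$ if $\tau_0$ is large.

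For $\tau\geq(\log n)^{1/\eta}$, take $M=\lfloor\tau^{1-2\eta}\rfloor$ in Lemma \ref{l:PCP}(ii). Then $|Q_M|\leq\tau^{1-\eta}$, and formulas with $M$ clauses are decided in size $n^{O(1)}\cost(f)$. This gives $\cost(f)\geq2^{\delta_0M}n^{-O(1)}\geq n^{\tau^{1-4\eta}}$. When $\tau=n^a$, the number $M$ is a fixed power of $n$, and the same construction proves (b).
\end{proof}

\section{From Tests to Constraint Satisfaction}\label{s:proof}

In this section we prove the results of Section \ref{s:main}. Section \ref{s:diagrams} shows that a test gives some weight to a graph containing large expanders. Section \ref{s:second} derives a second moment formula, and Section \ref{s:routing} embeds $Q$ in an expander. Sections \ref{s:background} and \ref{s:marked} build the random tensors at which $f$ is evaluated. The proof of Theorem \ref{t:main} is completed in Section \ref{s:final}.

We assume $\eta\leq1/20$ and prove Theorem \ref{t:main} with $8\eta$ in place of $\eta$. We may assume $D\geq2$. We may also assume $T\geq10$, since smaller instances can be solved exhaustively. Constants $C$ depend only on $k,\eta,\gamma,h,\Delta$. We fix two constants $\delta,\eps>0$ which are small in terms of these parameters, and then take $c$ small and $\tau_0$ large in terms of $\delta$ and $\eps$. Set
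\begin{align*}
y_i=\tau^{(1-6\eta)(1+\eta)^i},\qquad \phi_i=\eta^3(1+\eta)^{-3i/2},\qquad r=\frac{\log D}{\log y_0},\qquad \ell=r^3\log D.
\end{align*}
Our hypotheses give
\begin{align}\label{e:small}
T\leq y_0^{1-2\eta},\qquad D,N\leq n^{\eps},\qquad \ell\leq8c^4\log n.
\end{align}

\subsection{Diagrams}\label{s:diagrams}

Let $H_d(Y)$ be the Hermite tensors, defined by $\sum_d\langle\theta^{\otimes d},H_d(Y)\rangle/d!=e^{\langle\theta,Y\rangle-\|\theta\|^2/2}$. Write
\begin{align*}
f(Y)=\sum_{d=1}^D\frac{\langle F_d,H_d(Y)\rangle}{\sqrt{d!}},\qquad \sum_{d=1}^D\|F_d\|^2=1,
\end{align*}
where $F_d\in((\mathbb R^n)^{\otimes k})^{\otimes d}$ is symmetric in its $d$ factors. If $G$ has independent standard Gaussian entries, then $\bE H_d(G+A)=A^{\otimes d}$. For even $d$ and $v$ uniform on the sphere, $\bE v^{\otimes d}$ is the sum over perfect matchings of $[d]$ of the corresponding products of identity matrices, divided by $n(n+2)\cdots(n+d-2)$. It vanishes for odd $d$.

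\begin{proof}[Proof of Proposition \ref{p:upper}]
Let $d$ be the least even integer above $(2e)^3\tau$, so $d\leq n$. Take $F_d$ to be the unit tensor proportional to $\bE(v_1\otimes\cdots\otimes v_k)^{\otimes d}$, and let the other coefficients vanish. Then
\begin{align*}
(\bE_\beta f)^2=\frac{(\la^2n^{k/2})^d}{d!}\left(\frac{(d-1)!!}{n(n+2)\cdots(n+d-2)}\right)^k\geq\left(\frac{(d/\tau)^{k/2-1}}{(2e)^{k/2}}\right)^d\geq1.
\end{align*}
The polynomial has $n^{O(d)}$ monomials.
\end{proof}

A \emph{diagram} $\pi$ on $[d]$ is a $k$-tuple of partial matchings of $[d]$. We view it as a graph whose edges carry a \emph{mode} $q\in[k]$. It is \emph{closed} if all the matchings are perfect. The pairs $(i,q)\in[d]\times[k]$ are called \emph{ports}, and $F_d$ has one index for each port. Let $\tr_\pi$ contract the two indices at the ends of every edge. With $e(\pi)$ the number of edges, put
\begin{align*}
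w_d(\pi)=n^{-e(\pi)/2}\|\tr_\pi F_d\|.
\end{align*}
This is the norm of the orthogonal projection of $F_d$ onto the tensors having an identity matrix as a factor on each edge. Hence $w_d(\pi)\leq\|F_d\|$, and deleting edges cannot decrease $w_d(\pi)$.

For a fixed perfect matching $\sigma$ of $2u$ points, we have the standard identity
\begin{align}\label{e:matchings}
\sum_{\sigma'}m^{\#\text{cycles of }\sigma\cup\sigma'}=m(m+2)\cdots(m+2u-2)\leq m^ue^{u^2/m},
\end{align}
in which the term $\sigma'=\sigma$ equals $m^u$. With $m=n$, it shows that the Gram matrix of the unit tensors associated with closed diagrams has row sums at most $2$. Together with \eqref{e:test} and the formula for $\bE v^{\otimes d}$, this gives
\begin{align}\label{e:mean}
\sum_{\pi\text{ closed}}w_d(\pi)^2\leq2,\qquad 1\leq\sum_{d=2}^D\frac{\la^d}{\sqrt{d!}}\sum_{\pi\text{ closed}}w_d(\pi).
\end{align}

A nonempty graph is a $(y,\phi)$-\emph{expander} if at least $\phi|S|$ edges leave every set $S$ with $|S|\leq y$. It then has more than $y$ vertices. We will use the following \emph{decomposition} of a graph $H$, with a parameter $0<\kappa\leq1$ and a last level $i_0$. Scale-dependent expansion of this kind goes back to Koml\'os and Szemer\'edi \cite{KS}.

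Start with the single part $V(H)$ at a level $I\geq i_0$ with $y_I\geq|H|$. For $i=I-1,\dots,i_0$, treat each current part as follows. While its remainder contains a nonempty set $S$ with $|S|\leq y_i$, joined to the rest of the remainder by fewer than $\kappa\phi_i|S|$ edges, split off $S$ as a new part. If anything is left, it induces a $(y_i,\kappa\phi_i)$-expander with at most $y_{i+1}$ vertices. We call it a \emph{core of level} $i$ and set it aside.

At level $i$ we cut at most $\kappa\phi_i|H|$ edges, each inside a part of size at most $y_{i+1}$. The final parts which are not cores have size at most $y_{i_0}$.

\begin{lemma}\label{l:heavy}
There are $d\leq D$ and a closed diagram $\pi$ on $[d]$ such that $w_d(\pi)\geq D^{-2kd}$, and such that the cores in its decomposition with $\kappa=1$, $i_0=0$ contain more than $\eta d/r$ vertices.
\end{lemma}

\begin{proof}
Fix one decomposition for each closed diagram. Call the diagram \emph{tame} if its cores contain at most $\eta d/r$ vertices. We first count tame diagrams.

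Order the final parts so that every part at every level is an interval, and order the vertices inside a final part by their labels. There are at most $2^d$ sequences $s_1,s_2,\dots$ of sizes. For each of them there are at most $d!\,e^d\prod_js_j^{-s_j}$ ordered partitions.

For every port, record whether it is the right end of its edge, the left end of an edge inside a final part, or the left end of a cut edge. This gives $3^{kd}$ choices. The edges inside final parts can then be chosen in at most $\prod_js_j^{ks_j/2}$ ways. A cut edge is determined by its length in the ordering, and the logarithms of these lengths sum to at most
\begin{align*}
d\sum_{i\geq0}\phi_i\log y_{i+1}=d\,\eta^3(1+\eta)\log y_0\sum_{i\geq0}(1+\eta)^{-i/2}\leq\eta d\log y_0.
\end{align*}
Since $\sum_{t\geq1}t^{-2}<2$, at most $2^uP^2$ sequences of $u$ positive integers have product at most $P$. So the cut edges can be chosen in at most $2^{kd}y_0^{2\eta d}$ ways. Finally, tameness and $D^{1/r}=y_0$ give $\prod_js_j^{s_j}\leq y_0^{(1+\eta)d}$. The number of tame diagrams is therefore at most
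\begin{align*}
d!\,\big(Cy_0^{(k/2-1)(1+5\eta)}\big)^d\leq d!\,\big(C\tau^{k/2-1-\eta/2}\big)^d.
\end{align*}

By the Cauchy--Schwarz inequality, tame diagrams contribute at most $\sqrt2\sum_{d\geq2}(C\tau^{-\eta/2})^{d/2}\leq1/2$ to the last sum in \eqref{e:mean}. There are at most $D^{kd}$ closed diagrams on $[d]$. If the lemma failed, the diagrams which are not tame would contribute at most $\sum_{d\geq2}D^{-kd}<1/2$, a contradiction.
\end{proof}

In particular $D>y_0\geq T$ and $r>1$. In a graph with at most $D$ vertices, a core of level $i$ satisfies $(1+\eta)^i<r$. Hence $\phi_i\geq\phi_*:=\eta^3r^{-3/2}$.

\subsection{A Second Moment Formula}\label{s:second}

Let $m=\lfloor n^{1/4}\rfloor$. A \emph{template} consists of an amplitude $\alpha>0$ and of finitely many \emph{types} and \emph{bonds}.
\begin{itemize}
\item A bond $e$ has a mode, two sides, a dimension $m_e\geq m$ and a finite set $\Lambda_e$ of labels.
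\item A type $v$ has one port for each mode. A port is either \emph{free}, or attached to one side of a bond of the same mode. Several ports may be attached to the same side.
\item A type $v$ carries a deterministic tensor $B_v$, with an index in $\Lambda_e$ for each port attached to a bond $e$.
\end{itemize}
The template is \emph{unlabelled} if each $\Lambda_e$ is a singleton and each $B_v$ equals $1$.

Let $U_e$ be a matrix with rows indexed by $[n]\times\Lambda_e$ and with $m_e$ columns. Let $g_v$ be a tensor of order $k$, with an index in $[m_e]$ for a port attached to $e$, and an index in $[n]$ for a free port. All their entries are independent standard complex Gaussians, independent of the real Gaussian tensor $G$.

To each index of $g_v$ attached to $e$, apply $(m_en)^{-1/4}U_e$ or $(m_en)^{-1/4}\overline{U}_e$, according to the side. Contract the resulting labels with $B_v$ and multiply by $\sqrt\alpha$. This defines $A_v\in(\mathbb C^n)^{\otimes k}$, and we put
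\begin{align*}
\Psi=f\Big(G+\sum_vA_v\Big).
\end{align*}

A \emph{configuration} is a triple $(d,\psi,\pi)$ with $d\in[D]$. Here $\psi$ assigns types to some of the vertices in $[d]$, and $\pi$ is a diagram on $[d]$. Each edge of $\pi$ must join two typed vertices, through ports attached to opposite sides of one bond. A port of a typed vertex is \emph{open} if it is attached to a bond and not matched by $\pi$. Let $s$ be the number of typed vertices, and let $B_{\psi,\pi}$ be the contraction of $\bigotimes_iB_{\psi(i)}$ along $\pi$. The \emph{weight} of the configuration is
\begin{align}\label{e:weight}
\alpha^s\,w_d(\pi)^2\,\|B_{\psi,\pi}\|^2\prod_{\text{open ports}}\sqrt{m_e/n},
\end{align}
where $e$ is the bond of the port.

\begin{lemma}\label{l:second}
Let $\mathcal D$ be a set of multi-degrees and $E_0$ a set of bonds. Keep the terms of $\Psi$ whose degrees in the tensors $g_v$ form an element of $\mathcal D$, and take the expectation over $(U_e)_{e\in E_0}$. The second moment of the result is $1+O(D^2/m)$ times the total weight of the configurations which have $(|\psi^{-1}(v)|)_v\in\mathcal D$ and no open port on $E_0$.
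\end{lemma}

\begin{proof}
For fixed $U$, we have $A_v=L_v(U)g_v$ with a linear map $L_v(U)$. For two values $U,U'$,
\begin{align*}
\bE_{G,g}\Psi(U)\overline{\Psi(U')}=\sum_d\Big\langle F_d,\Big(I+\sum_vL_v(U)L_v(U')^*\Big)^{\otimes d}F_d\Big\rangle.
\end{align*}
Indeed, if the two copies of $f$ are replaced by Hermite generating functions with parameters $\theta$ and $\theta'$, both sides equal $\exp\langle\theta,(I+\sum_vL_v(U)L_v(U')^*)\theta'\rangle$.

Expanding the tensor power gives $\sum_{d,\psi}\langle\Theta_{d,\psi}(U),\Theta_{d,\psi}(U')\rangle$. Here $\Theta_{d,\psi}$ is obtained from $F_d$ by applying $L_{\psi(i)}^\top$ at each typed vertex $i$. Rescaling the $g_v$ shows that selecting multi-degrees amounts to selecting $\psi$. It remains to compute, for fixed $d$ and $\psi$, the second moment of $\Theta_{d,\psi}$ averaged over $(U_e)_{e\in E_0}$.

The entries of $\Theta_{d,\psi}$ are obtained by contracting $\Phi=F_d\otimes\bigotimes_iB_{\psi(i)}$ with one entry of $U_e$ or $\overline U_e$ at each attached port. Expand these products in Wick monomials \cite{Janson}. The terms are indexed by the diagrams $\pi$ for which $(d,\psi,\pi)$ is a configuration, and the remaining Wick monomial has one factor for each open port. The expectation over $(U_e)_{e\in E_0}$ keeps exactly the terms with no open port on $E_0$.

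By Wick's formula, the second moment is a sum over triples $(\pi,\pi',\sigma)$. Here $\sigma$ is a bijection between the open ports of $\pi$ and $\pi'$ which preserves bonds and sides. Apart from the common normalization, the term of a triple is
\begin{align*}
\langle\tr_\pi\Phi,\sigma\tr_{\pi'}\Phi\rangle\prod_em_e^{c_e},
\end{align*}
where $c_e$ counts the column indices of $U_e$ which remain free.

Suppose that $\pi$ has $p_e$ edges and $o_e$ open ports on $e$. Introduce one extra point for each open port. Then $\pi$ and $(\pi',\sigma)$ define two perfect matchings of the same $2(p_e+o_e)$ points, and $c_e$ is the number of cycles in their union. The diagonal term $\pi'=\pi$, $\sigma=\mathrm{id}$ has $c_e=p_e+o_e$. After multiplication by the normalization $\alpha^s\prod_e(m_en)^{-p_e-o_e/2}$, it equals \eqref{e:weight}.

In the other terms, bound the inner product by $(\|\tr_\pi\Phi\|^2+\|\tr_{\pi'}\Phi\|^2)/2$ and use the symmetry between $\pi$ and $\pi'$. Since $\sum_e(p_e+o_e)\leq kD$, the identity \eqref{e:matchings} bounds their sum by $e^{k^2D^2/m}-1$ times the sum of the diagonal terms.
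\end{proof}

\subsection{Embedding the Constraint Graph}\label{s:routing}

We begin with a standard pruning argument.

\begin{lemma}\label{l:prune}
Let $Q$ have $T$ vertices and expansion $h$. After deleting $u\leq hT/12$ edges, the remaining graph has an induced subgraph with expansion $h/4$ and at least $T-4u/h$ vertices.
\end{lemma}

\begin{proof}
Repeatedly remove a set $S$ with at most half of the current vertices and fewer than $h|S|/4$ edges to the others. Let $R$ be the union removed so far. If $|R|\leq2T/3$, counting the edges of $Q$ which leave $R$ gives $h|R|/2\leq h|R|/4+u$. Thus $|R|\leq4u/h\leq T/3$. The next removal again leaves $|R|\leq2T/3$, so the bound persists.
\end{proof}

The choice of endpoints in the next proof is a form of dependent random choice \cite{FS}.

\begin{lemma}\label{l:route}
Let $H$ be a $(y_i,\eta\phi_i/8)$-expander with maximum degree at most $k$ and $|H|\leq\min\{y_{i+1},D\}$. There is a subgraph $Q'\subseteq Q$ with expansion $h/4$ which misses at most $C\delta T$ vertices and edges of $Q$, and there are trees $K_a\subseteq H$ with roots $p_a$, for $a\in Q'$, such that:
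\begin{enumerate}
\item[(i)] $K_a$ meets $K_b$ whenever $ab$ is an edge of $Q'$;
\item[(ii)] every vertex of $H$ lies in at most $4\Delta$ trees;
\item[(iii)] $K=\bigcup_aK_a$ is connected, has at most $CT\ell$ vertices, and has at most $|K|+\Delta T$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y=y_i$ and $\phi=\eta\phi_i/8$. Let $P$ be the lazy walk which crosses each incident edge with probability $1/(2k)$. It is symmetric and $0\preceq P\preceq I$. Put $\mathcal E(g)=\langle g,(I-P)g\rangle$.

If $g\geq0$ is supported on at most $y$ vertices, its level sets give $\sum_{uv\in E(H)}|g(u)^2-g(v)^2|\geq\phi\|g\|^2$. By the Cauchy--Schwarz inequality, $\mathcal E(g)\geq\phi^2\|g\|^2/(4k^2)$. For a probability vector $p$, apply this to $g=(p-1/y)_+$. Since $\|g\|^2\geq\|p\|^2-2/y$ and $\mathcal E(g)\leq\mathcal E(p)$,
\begin{align*}
\|Pp\|^2-\frac2y\leq\|p\|^2-\mathcal E(p)-\frac2y\leq\Big(1-\frac{\phi^2}{4k^2}\Big)\Big(\|p\|^2-\frac2y\Big).
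\end{align*}
Take $t=\lceil4k^2\phi^{-2}\log y\rceil$. The rows of $P^t$ have squared norm at most $3/y$, so the entries of $\Pi=P^{2t}$ are at most $3/y$. Since $\phi^{-2}\leq C(\log y/\log y_0)^3$, we have $t\leq C\ell$ and $t\leq C(\log y)^4$.

Choose a uniform vertex $u$, and then choose the $p_a$ independently with law $\Pi(u,\cdot)$. For each edge $ab$ of $Q$, independently run a walk of $4t$ steps from $p_a$, conditioned to end at $p_b$. Discard the edge if $\Pi^2(p_a,p_b)<\delta/|H|$. The pair $(p_a,p_b)$ has law $\Pi^2(\cdot,\cdot)/|H|$, so this has probability at most $\delta$.

Given $u$, a trajectory which is not discarded has probability at most $9|H|/(\delta y^2)$ times the product of its transition probabilities. As $P$ is doubly stochastic, the probability that the walk is kept and visits a given vertex is at most $9(4t+1)|H|/(\delta y^2)$. The walks of two edges without a common endpoint are independent given $u$. Discard both edges if their walks were kept and intersect. For a given edge, this has probability at most
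\begin{align*}
\frac{9\Delta T(4t+1)^2|H|}{\delta y^2}\leq\frac{C(\log y)^8}{\delta y^{\eta}}\leq\delta,
\end{align*}
by \eqref{e:small} and $|H|\leq y^{1+\eta}$. Fix an outcome in which at most $\delta\Delta T$ edges are discarded, and obtain $Q'$ from Lemma \ref{l:prune}.

Start with $K_a=\{p_a\}$ and go through the edges $ab$ of $Q'$ in any order. If $K_a$ and $K_b$ are disjoint, find inside the walk of $ab$ a path from $K_a$ to $K_b$ whose interior avoids both, and add it to both. They remain trees, and (i) holds at the end.

The edges of $Q'$ whose walks visit a given vertex pairwise share an endpoint. There are at most $2\Delta$ of them, which gives (ii). The interior of a new path avoids every earlier path, because an earlier path either lies in $K_a\cup K_b$ or comes from a disjoint walk. So the paths have disjoint interiors, and $K$ has at most $|K|+\Delta T$ edges. The rest of (iii) follows from (i) and $t\leq C\ell$.
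\end{proof}

\subsection{The Background}\label{s:background}

Let $\Gamma$ be the disjoint union of the cores in Lemma \ref{l:heavy}. The \emph{background} is the following unlabelled template. Its types are the vertices of $\Gamma$. Each edge of $\Gamma$ gives a bond of dimension $m^3$, with the two ends of the edge attached to opposite sides. All other ports are free. The amplitude is $\alpha=D^{5kr/\eta}$, which is at most $n$ by \eqref{e:small}.

Let $\cW$ be the total weight of the background configurations. Put $\rho=m^{-1/2}$, so that an open port contributes a factor at most $\rho$ to \eqref{e:weight}.

\begin{lemma}\label{l:pattern}
We have $\cW\geq4$. There are $Q'$, $K_a$, $p_a$ and $K$ as in Lemma \ref{l:route}, with $|K|\leq D$ and with modes on the edges of $K$, and a homomorphism $\chi:K\to\Gamma$ preserving modes, with the following property. The background configurations in which $\pi$ contains a copy of $K$, with modes preserved and $\psi=\chi$ on the copy, have total weight at least $n^{-\eps T}\cW$.
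\end{lemma}

\begin{proof}
In the diagram of Lemma \ref{l:heavy}, give each vertex of $\Gamma$ its own type and keep only the edges of $\Gamma$. This configuration has no open port. Its weight is at least $\alpha^{\eta d/r}D^{-4kd}\geq4$.

Call a configuration with $s$ typed vertices \emph{bad} if it has at least $\phi_*s/2$ open ports. For each $d$ there are at most $D^{(k+2)s}$ configurations with $s$ typed vertices. By \eqref{e:small} and $r^{5/2}\log D\leq\ell$, we have $\alpha D^{k+2}\rho^{\phi_*/2}\leq1/2$. So bad configurations have total weight at most $\sum_d\|F_d\|^2\sum_{s\geq0}2^{-s}=2\leq\cW/2$.

Consider a configuration which is not bad. There is a core $\Gamma_0$, of level $i$ say, such that the subgraph $H_0$ of $\pi$ induced by $\psi^{-1}(\Gamma_0)$ has fewer than $\phi_i|H_0|/2$ open ports. Let $S\subseteq V(H_0)$ with $|S|\leq y_i$, and put $\mu(v)=|S\cap\psi^{-1}(v)|$. On the bond of an edge $vv'$ of $\Gamma_0$, at least $|\mu(v)-\mu(v')|$ ports of $S$ are not matched inside $S$. The level sets of $\mu$ have size at most $y_i$, so the expansion of $\Gamma_0$ gives
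\begin{align}\label{e:cover}
\#\{\text{edges leaving }S\}+\#\{\text{open ports in }S\}\geq\sum_{vv'}|\mu(v)-\mu(v')|\geq\phi_i|S|.
\end{align}

Decompose $H_0$ with $\kappa=\eta/8$ and last level $i$. This cuts at most $\kappa|H_0|\sum_{j\geq i}\phi_j\leq\phi_i|H_0|/4$ edges. If there were no core, summing \eqref{e:cover} over the parts would give at least $\phi_i|H_0|/2$ open ports. So there is a core, and Lemma \ref{l:route} finds a graph $K$ inside it. Let $\chi$ be the restriction of $\psi$ to $K$.

We count the isomorphism classes of the pairs $(K,\chi)$ which arise. A rooted spanning tree of $K$ with its modes is described by at most $k$ bits per vertex. There are at most $\Delta T+1$ further edges, each with at most $kD^2$ choices. The map $\chi$ is determined by its value at the root, because a vertex of $\Gamma$ has at most one edge of each mode. So there are at most $e^{CT\ell}\leq n^{\eps T}/2$ classes. One of them occurs in configurations of total weight at least $n^{-\eps T}\cW$. We fix it, together with one choice of $Q'$ and of the rooted trees.
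\end{proof}

\subsection{Marking a Copy of the Constraint Graph}\label{s:marked}

We extend the background by a \emph{new type} for each vertex of $K$ and a \emph{new bond} for each edge of $K$. The two ends of an edge of $K$ are attached to opposite sides of its bond. Every other port $(v,q)$ of a new type is treated in the same way as the port $(\chi(v),q)$: it is free, or attached to the same side of the same background bond.

Given $J\subseteq E(K)$, the new bonds in $J$ have dimension $m^2$ and the other new bonds have dimension $m$. For now, the template is unlabelled. Define
\begin{align}\label{e:R}
R_0=\text{the coefficient of }z^{|Q'|}\text{ in }f\Big(G+\sum_{v\in\Gamma}A_v+\sum_{v\in K}z^{\#\{a:\,p_a=v\}}A_v\Big).
\end{align}
By Lemma \ref{l:second}, $\bE|R_0|^2$ is governed by the configurations with $\sum_{a\in Q'}|\psi^{-1}(p_a)|=|Q'|$. We call these \emph{admissible}. Let $\cM(J)$ be their total weight, and let $\cM_j(J)$ be the weight of those with exactly $j$ open ports on new bonds.

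\begin{lemma}\label{l:weights}
For all $J$ and $j$, we have $\cM(J)\geq n^{-\eps T}\cW$ and $\cM_j(J)\leq2D^2n^{-j/10}\cW$.
\end{lemma}

\begin{proof}
Replacing each new type $v$ by $\chi(v)$ maps admissible configurations to background configurations. Each configuration in Lemma \ref{l:pattern} has a preimage of the same weight, obtained by giving the new types to one copy of $K$. This proves the first bound.

A preimage with $j$ open ports on new bonds has at most $\rho^j$ times the weight of its image. Group its vertices of new type into components, using the edges on new bonds. A component without an open port on a new bond covers the connected graph $K$, and contributes at least $|Q'|$ to $\sum_a|\psi^{-1}(p_a)|$. So there is at most one such component, and there are at most $j+1$ components in all.

Given $\pi$, a component and its types are determined by one of its vertices and the type of that vertex. Hence a background configuration has at most $(D^2+1)^{j+1}$ such preimages. Finally, $(D^2+1)\rho\leq n^{-1/10}$.
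\end{proof}

In a configuration, call a variable $a\in Q'$ \emph{sound} if each vertex of $K_a$ has exactly one preimage under $\psi$, and no port on a bond of $K_a$ is open.

\begin{lemma}\label{l:sound}
There is a constant $C_1$, depending only on $h$ and $\Delta$, such that in an admissible configuration with $j$ open ports on new bonds, at most $C_1j$ variables are not sound.
\end{lemma}

\begin{proof}
Let $\mu(v)=|\psi^{-1}(v)|$. For an edge $vv'$ of $K$, its bond has at least $|\mu(v)-\mu(v')|$ open ports. For each edge $ab$ of $Q'$, join $p_a$ to $p_b$ inside $K_a\cup K_b$. By Lemma \ref{l:route}(ii),
\begin{align*}
\sum_{ab\in E(Q')}|\mu(p_a)-\mu(p_b)|\leq4\Delta^2j.
\end{align*}
Let $\mu_0$ be a median of the numbers $\mu(p_a)$. The expansion of $Q'$, applied to level sets, gives $\sum_a|\mu(p_a)-\mu_0|\leq16\Delta^2j/h$. The mean of these numbers is $1$, so $\sum_a|\mu(p_a)-1|\leq32\Delta^2j/h$.

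At most $4\Delta j$ trees have an open port on one of their bonds. On every other tree $\mu$ is constant, and its variable is sound if $\mu(p_a)=1$.
\end{proof}

Put $c_1=\min\{1,\gamma/\Delta\}/(2C_1)$. We now fix $J$ to maximize $\cM(J)n^{-|J|/20}$. Lemma \ref{l:weights} gives $\cM(J)\leq4D^2\cW$, and comparison with $J=\emptyset$ gives $|J|\leq40\eps T$.

Delete from $Q'$ all edges at those variables whose trees contain an edge of $J$, and apply Lemma \ref{l:prune}. We obtain a connected subgraph $Q^*$ which misses at most $C(\delta+\eps)T$ vertices and edges of $Q$. The graph $K^*=\bigcup_{a\in Q^*}K_a$ is connected and has no edge in $J$.

Let $Z$ be the part of $R_0$ which has degree exactly one in each $g_v$, $v\in K^*$, averaged over the matrices $U_e$, $e\in E(K^*)$. It is an orthogonal projection of $R_0$.

\begin{lemma}\label{l:Z}
We have $\bE|Z|^2\geq n^{-\eps T}\cW/2$ and $\bE|R_0-Z|^2=o(\bE|Z|^2)$.
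\end{lemma}

\begin{proof}
By Lemmas \ref{l:second} and \ref{l:weights}, it suffices to show that the admissible configurations which do not count towards $Z$ have weight $o(\cM(J))$.

Let $e\notin J$. Adding $e$ to $J$ multiplies the factor of each open port on $e$ by $1/\rho$. So the configurations with an open port on $e$ have weight at most $\rho\cM(J\cup\{e\})\leq\rho n^{1/20}\cM(J)$. The sum over the at most $kD$ edges of $K^*$ is $o(\cM(J))$.

If there is no open port on the bonds of $K^*$, then $|\psi^{-1}(v)|$ is constant on $K^*$. If this constant is not $1$, no variable of $Q^*$ is sound, and Lemma \ref{l:sound} gives $j\geq c_1T$. By Lemma \ref{l:weights}, these configurations have weight at most $4D^2n^{-c_1T/10}\cW=o(\cM(J))$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:final}

We insert an instance by labelling the bonds of $K^*$. For a vertex or an edge $x$ of $K^*$, let $V_x$ be the set of variables $a\in Q^*$ with $x\in K_a$. It has at most $4\Delta$ elements. Give the bond $e\in E(K^*)$ the label set $\Lambda_e=[N]^{V_e}$.

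For $v\in K^*$ and $\sigma\in[N]^{V_v}$, let $\theta_{v,\sigma}$ be independent and uniform on the unit circle. Given an instance, put
\begin{align*}
B_v=\sum_\sigma\theta_{v,\sigma}\bigotimes_{e\in E(K^*),\,e\ni v}\mathbf e_{\sigma|V_e}.
\end{align*}
Here $\mathbf e$ denotes a standard basis vector, and the sum is over the $\sigma$ which satisfy all constraints of $Q^*$ between variables in $V_v$. The other types and bonds stay unlabelled. Let $R$ be the coefficient \eqref{e:R} for this template.

The variable $Z$ does not depend on the instance, on the phases, or on the matrices $U_e$ with $e\in E(K^*)$. Let $\widetilde\bP$ be the law with density $|Z|^2/\bE|Z|^2$.

\begin{proof}[Step 1: instances far from satisfiable]
Suppose that every assignment violates at least $\gamma T$ constraints. Consider an admissible configuration with $j$ open ports on new bonds. By the triangle inequality, $\|B_{\psi,\pi}\|$ is at most the number of ways to choose an allowed $\sigma$ at each vertex with type in $K^*$, so that the labels agree along the edges of $\pi$.

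If such a choice exists, it gives each sound variable of $Q^*$ a single value. These values satisfy every constraint of $Q^*$ between sound variables, because the two trees share a vertex. Thus $\gamma T\leq C(\delta+\eps)T+\Delta C_1j$, and so $j\geq c_1T$.

The value of $a$ is constant on each component of the part of $\pi$ which lies over $K_a$. Each such component contains a preimage of $p_a$ or an open port on a bond of $K_a$. Hence there are at most $N^{T+4\Delta j}$ choices. We apply Lemma \ref{l:second} conditionally on the phases, and then Lemma \ref{l:weights}. As $\eps$ is small in terms of $c_1$,
\begin{align*}
\bE|R|^2\leq4D^2\cW\sum_{j\geq c_1T}N^{2T+8\Delta j}n^{-j/10}\leq8D^2n^{-c_1T/20}\cW.
\end{align*}
By Lemma \ref{l:Z} and \eqref{e:small},
\begin{align}\label{e:no}
\widetilde\bP\big(|R|\geq|Z|/4\big)\leq\frac{16\,\bE|R|^2}{\bE|Z|^2}=o(1/D).
\end{align}
\end{proof}

\begin{proof}[Step 2: satisfiable instances]
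Let $\sigma^*$ be a solution. Multiply $\theta_{v,\sigma}$ by $\zeta$ whenever $\sigma\neq\sigma^*|V_v$. This turns $R$ into a polynomial $R(\zeta)$ of degree at most $D$.

Write $\theta_v=\theta_{v,\sigma^*|V_v}$ and $\theta=\prod_{v\in K^*}\theta_v$. The value $R(0)$ is the unlabelled coefficient $R_0$, with each $g_v$ replaced by $\theta_vg_v$, and each $U_e$ replaced by its block with label $\sigma^*|V_e$. Since $Z$ is linear in each $g_v$, $v\in K^*$, the pair $(R(0),\theta Z)$ has the same law as $(R_0,Z)$. By Lemma \ref{l:Z},
\begin{align*}
\widetilde\bP\big(|R(0)|<|Z|/2\big)\leq\frac{4\,\bE|R(0)-\theta Z|^2}{\bE|Z|^2}=o(1).
\end{align*}
Now $R(0)$ is the average of $R(\zeta)$ over the $(D+1)$-th roots of unity. For each root, $(R(\zeta),Z)$ has the same law as $(R,Z)$ under $\widetilde\bP$. Therefore
\begin{align}\label{e:yes}
\widetilde\bP\big(|R|\geq|Z|/2\big)\geq\frac1{2(D+1)}.
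\end{align}
\end{proof}

\begin{proof}[Step 3: the circuit]
We fix the randomness as in Adleman's argument \cite{Adleman}. Draw $L=\lceil CDTN^2\rceil\leq n^{1/2}$ independent samples of $(G,g,U,\theta)$ from $\widetilde\bP$. There are at most $2^{\Delta TN^2}$ instances. By \eqref{e:no}, \eqref{e:yes} and the Chernoff bound, the following hold for all instances at once with probability at least $1/2$:
\begin{itemize}
\item for a satisfiable instance, at least $L/(3(D+1))$ samples have $|R|\geq|Z|/2$;
\item for an instance far from satisfiable, at most $L/(10(D+1))$ samples have $|R|\geq|Z|/4$.
\end{itemize}

We also need the samples to have moderate size. First, $\widetilde\bP(|Z|<n^{-T})\leq n^{-2T}/\bE|Z|^2\leq n^{-T}$. Second, $Z$ is a polynomial of degree at most $(k+1)D$ in Gaussian variables. Hypercontractivity \cite{Janson} gives $\widetilde\bP(\Omega)\leq3^{(k+1)D}\bP(\Omega)^{1/2}$ for every event $\Omega$. So, with probability $1-o(1)$, every sample has $|Z|\geq n^{-T}$ and has all Gaussian coordinates bounded by $n$. We store one family of samples with all these properties, and the values $|Z|$, to polynomially many bits.

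Given an instance and a sample, the tensors $A_v$ can be computed in polynomial size, and their entries are bounded by $n^C$. The coefficient \eqref{e:R} is a discrete Fourier coefficient of $DT+1$ values of $f$ at complex tensors. Each value $f(Y_1+\mathrm iY_2)$ is obtained by interpolation from $f(Y_1+sY_2)$, $s=0,\dots,D$, with coefficients bounded by $n^{CD}$. Since $\sum_d\|F_d\|^2=1$, the Lipschitz constant of $f$ on tensors with entries bounded by $n^C$ is at most $n^{C'D}$.

As $(D+T)\log n=o(n)$, evaluations of $f$ with precision $2^{-n}$ determine $R$ with error $o(n^{-T})$. The circuit counts the samples whose computed value of $|R|$ exceeds $3|Z|/8$, and accepts if there are at least $L/(3(D+1))$ of them. It solves $\Gap(Q,N,\gamma)$ and has size at most $n^C\cost(f)$. This finishes the proof of Theorem \ref{t:main}.
\end{proof}

\end{document}
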